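\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathsf W_2}
\newcommand{\KL}{D_{\mathsf{KL}}}
\newcommand{\I}{\mathbf I_p}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Prox}{Prox}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Optimal Parallel Time for Sampling\\ Isotropic Log-Concave Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

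\begin{document}
\maketitle

\begin{abstract}
We determine how much time is needed to sample from an isotropic log-concave distribution on $\RR^p$ when $R$ first-order queries can be made simultaneously. No smoothness or strong convexity is assumed, and uniform distributions on convex bodies are included. For Wasserstein accuracy $\eps\sqrt p$, with $\eps$ any sufficiently small constant, the optimal number of rounds is
\[
\frac pR+\Big(\frac{p}{\log(eR)}\Big)^{1/3},
\]
up to powers of $\log p$, for every $R$ between $1$ and $e^p$. The speed-up is thus linear up to $R=p^{2/3}$. At that point about $p^{1/3}$ rounds and $p$ queries suffice, and neither number can be reduced with polynomially many processors. The upper bound depends polynomially on $1/\eps$. The lower bound also holds in total variation.
\end{abstract}

\section{Introduction}

On parallel hardware, the running time of an iterative method is governed by the number of steps that must be performed one after another. In convex optimization, this number has been studied since the work of Nemirovski \cite{nem}. It is now known that simultaneous gradient evaluations can shorten nonsmooth minimization by polynomial factors \cite{dbw,bjlls,resque}.

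For sampling, the theory has concentrated on densities $\pi\propto e^{-f}$ with a smooth and strongly convex potential. Let $\kappa$ be the condition number of $f$. The parallelized midpoint methods of Shen and Lee \cite{sl} and of Yu and Dalalyan \cite{yd} need $\kappa$ rounds up to logarithmic factors, as do the Picard methods of \cite{acv,zs}. When $\kappa$ is bounded, the picture is nearly complete: of order $\log p$ rounds are necessary and sufficient with polynomially many processors \cite{zs,dog}, and for $\kappa=2$ even $p^{o(1)}$ sequential queries are enough \cite{oai}.

Large gains from parallelism must therefore be sought among ill-conditioned targets. Part of the ill-conditioning can be removed by an affine change of variables that makes $\pi$ isotropic, that is, centered with identity covariance. What remains may be arbitrarily severe. An isotropic density can have steep walls or hard constraints, so that $\kappa$ is infinite and the results above say nothing. Sampling from such densities is the central problem in the theory of geometric random walks \cite{kls,lv}, and these walks make at least linearly many sequential steps. We know of no published bound for this class in which the number of rounds is sublinear in $p$.

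This paper makes two contributions.
\begin{itemize}
\item \textbf{A parallel sampler with no condition number.} Theorem~\ref{thm:up} shows that every approximately isotropic log-concave distribution can be sampled to accuracy $\eps\sqrt p$ in
\[
\cT(p,R):=\frac pR+\Big(\frac p{\log(eR)}\Big)^{1/3}
\]
rounds, up to a factor polynomial in $\log p$ and $1/\eps$.
\item \textbf{A matching lower bound for every $R$.} Theorem~\ref{thm:low} shows that every randomized algorithm needs $c\,\cT(p,R)/\log p$ rounds, already for exactly isotropic symmetric convex bodies.
\end{itemize}

Yu and Dalalyan \cite{yd} asked for the time needed to reach a prescribed accuracy, both when parallel units are abundant and when their number is fixed. They measured accuracy by the Wasserstein distance relative to the scale of the target. For isotropic log-concave targets and constant relative accuracy, the two theorems answer the question in both settings, up to logarithms.
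\begin{description}
\item[Abundant parallel units:] The time is $(p/\log R)^{1/3}$. Polylogarithmic time requires almost exponentially many units.
\item[Few parallel units:] For $R\leqslant p^{2/3}$ the time is $p/R$. Parallelization then costs nothing in total number of queries.
\end{description}

\textbf{Notation.} We assume $p\geqslant2$. The Euclidean norm is $|\cdot|$, the closed ball of center $x$ and radius $r$ is $B(x,r)$, and $\Pi_r$ is the projection onto $B(0,r)$. The letter $\xi$, with or without indices, stands for a standard Gaussian vector. We write $\|Z\|_{\mathbb L_q}=(\E|Z|^q)^{1/q}$. The Wasserstein-2 distance is $\W$ and the Kullback--Leibler divergence is $\KL$. A gauge is a finite, nonnegative, convex and positively homogeneous function. The symbols $c,C$ denote positive universal constants that may change from line to line.

\section{Parallelized implicit discretization: the upper bound}\label{sec:up}

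Let $f:\RR^p\to\RR\cup\{+\infty\}$ be convex, with $0<\int e^{-f}<\infty$, and let $\pi\propto e^{-f}$. A \emph{query} at $x$ returns one of the following:
\begin{itemize}
\item the value $f(x)$ and a subgradient of $f$ at $x$;
\item a vector $n\ne0$ such that $\ip n{x'-x}\leqslant0$ for all $x'\in\dom f$.
\end{itemize}
One of these always exists, and only the first is possible in the interior of $\dom f$. For a convex body this is the usual separation oracle. In one \emph{round}, an algorithm makes at most $R$ queries, chosen as functions of its random seed and of the answers from earlier rounds. As in \cite{yd}, time is the number of rounds.

\begin{assumption}\label{asm}
For a known $\lambda\geqslant1$, the mean $\bar x$ and the covariance $\Sigma$ of $\pi$ satisfy
\[
\lambda^{-1}\I\preccurlyeq\Sigma\preccurlyeq\I,\qquad |\bar x|\leqslant\frac1{10\sqrt\lambda}.
\]
\end{assumption}

The isotropic case is $\lambda=1$, $\bar x=0$. The assumption implies that $0$ is interior to $\dom f$. After one query we may normalize $f(0)=0$.

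The algorithm first replaces $f$ by a Lipschitz function and then smooths it. For a level $b\geqslant10p$ and a radius $\sigma>0$, set
\begin{equation}\label{eq:phi}
\varphi(x)=\inf_{s\geqslant1}\{sf(x/s)+(s-1)b\},\qquad F(x)=\E\,\varphi(x+\sigma\xi).
\end{equation}
An approximate subgradient $g(x)$ of $\varphi$ can be computed by bisection on the segment $[0,x]$.

Ignore for the moment factors polynomial in $\lambda$, $1/\eps$ and $\log p$. The function $\varphi$ is then $p$-Lipschitz, and we can afford an error of order $p$ in the potential. The usual estimate $F-\varphi\lesssim\sigma p^{3/2}$ would force $\sigma\approx p^{-1/2}$. The key observation is that the subgradients of $\varphi$ form a set whose \emph{Gaussian width} is of order $p$, the same order as its radius. We deduce this from a comparison theorem of Bizeul and Klartag \cite{bk}. It allows us to take $\sigma\approx1$.

Next, one step of stochastic localization \cite{eldan} supplies strong convexity. We draw $y\sim\mathcal N(0,t\I)$ and consider
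\[
U_y(x)=F(x)+\frac t2|x|^2-\ip yx .
\]
We sample from $e^{-U_y}$ with the implicit Euler discretization of the Langevin diffusion \cite{bernton,wib}, with step size $h$. With $\mu=t+1/h$, it reads $\vartheta_0=0$ and
\begin{equation}\label{eq:chain}
\vartheta_{k+1}=\Prox(\omega_k),\qquad
\omega_k=\frac{\vartheta_k+hy+\sqrt{2h}\,\xi_{k+1}}{1+ht},
\end{equation}
where $\Prox(\omega)=\argmin_x\{F(x)+\frac\mu2|x-\omega|^2\}$. The width bound gives $\tr\nabla^2F\lesssim p$ everywhere. For this reason only polylogarithmically many steps are needed.

\begin{algorithm}[ht]
\caption{Parallelized implicit Langevin Monte Carlo (pILMC)}\label{alg:out}
\begin{algorithmic}[1]
\State Draw $y\sim\mathcal N(0,t\I)$ and $k_*$ uniformly from $\{1,\dots,K\}$. Set $\hat\vartheta_0=0$.
\For{$k=0$ to $k_*-1$}
\State $\hat\omega_k=(\hat\vartheta_k+hy+\sqrt{2h}\,\xi_{k+1})/(1+ht)$.
\State Let $\hat\vartheta_{k+1}$ be the output of Algorithm~\ref{alg:in} on the input $\Pi_r\hat\omega_k$.
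\EndFor
\State \Return $\hat\vartheta_{k_*}$.
\end{algorithmic}
\end{algorithm}

All the parallelism lies in the computation of $\Prox$. One batch of subgradients drawn around a point $q$ gives, after reweighting, unbiased gradient estimates throughout a ball $B(q,a)$ with $a\approx\sigma$. With momentum, about $(D/a)^{2/3}$ such balls suffice to reach a minimizer at distance $D$. Here $D\approx\sqrt p$, which explains the exponent $1/3$. The usual radius $\sigma\approx p^{-1/2}$ would give $2/3$.

Algorithm~\ref{alg:in} is a simplified version of known methods. Ball acceleration is from \cite{bjlls,ball}, the reweighted estimator is that of \cite{resque}, and the damping by $\gamma_k$ follows \cite{ms}. We give a full analysis because our smoothing radius is nonstandard and our subgradients are inexact. The parameters of both algorithms are specified in Appendix~\ref{app:up}.

\begin{algorithm}[ht]
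\caption{Parallel approximation of $\Prox(\omega)$}\label{alg:in}
\begin{algorithmic}[1]
\State $x_0=z_0=0$.
\For{$k=0$ to $N-1$}
\State $q=(A_kx_k+z_k)/(A_k+1)$. Draw fresh vectors $\xi_i,\xi_i'$, $i=1,\dots,n$.
\State Compute $g(q+\sigma\xi_i)$ and $g(q+\sigma\xi_i')$, $i=1,\dots,n$. \Comment{in parallel}
\State Define $\widehat\cG(u,\xi)=\exp\big\{\frac{\ip{u-q}\xi}\sigma-\frac{|u-q|^2}{2\sigma^2}\big\}\,g(q+\sigma\xi)+\mu(u-\omega)$.
\State Set $u_1=q$. For $i<n$, let $u_{i+1}$ be the projection of $u_i-\frac a{G\sqrt n}\widehat\cG(u_i,\xi_i)$ onto $B(q,a)$.
\State $\bar u=\frac1n\sum_iu_i$,\quad $\hat g=\frac1n\sum_i\widehat\cG(u_i,\xi_i)$,\quad $g'=\frac1n\sum_i\widehat\cG(u_i,\xi_i')$.
\State $\gamma_k=\min\{1,w/|\hat g|\}$,\quad $A_{k+1}=A_k+\gamma_k$.
\State $x_{k+1}=\{(1-\gamma_k)A_kx_k+\gamma_k(A_k+1)\bar u\}/A_{k+1}$,\quad $z_{k+1}=\Pi_D(z_k-\beta\gamma_kg')$.
\EndFor
\State \Return $\Pi_Dx_N$.
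\end{algorithmic}
\end{algorithm}

The following theorem is our main result. All proofs are given in the appendices.

\begin{theorem}\label{thm:up}
Let $\pi$ be log-concave and satisfy Assumption~\ref{asm}. Let $\eps\in(0,1/2]$ and $1\leqslant R\leqslant e^p$, and set $L=(\lambda/\eps)\log(ep)$. The parameters can be chosen as functions of $(p,\lambda,\eps,R)$ so that Algorithm~\ref{alg:out} always terminates within
\[
L^C\Big\{\frac pR+\Big(\frac p{\log(eR)}\Big)^{1/3}\Big\}
\]
rounds of at most $R$ queries, and the law $\nu^{\mathsf{pILMC}}$ of its output satisfies
\[
\W(\nu^{\mathsf{pILMC}},\pi)\leqslant\eps\sqrt p+|\bar x| .
\]
\end{theorem}

The term $|\bar x|$ is at most $0.1$ and vanishes for centered targets. No warm start is required, and no bound on $f$ or its derivatives enters the result.

\section{Parallel sampling from convex bodies: the lower bound}\label{sec:low}

A convex body is called isotropic if its uniform distribution is isotropic. For an origin-symmetric body $\cK$, let $\|\cdot\|_\cK$ be the norm with unit ball $\cK$. If $\cK$ is isotropic, then so is the distribution with the finite potential
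\[
f_\cK(x)=\sqrt{(p+1)(p+2)}\,\|x\|_\cK .
\]
We let each query return $\|x\|_\cK$ and a subgradient of this norm. From these one can answer the queries of Section~\ref{sec:up} for either distribution.

\begin{theorem}\label{thm:low}
There are universal constants $c>0$ and $p_0$ with the following property. Let $p\geqslant p_0$ and $R\geqslant1$. Consider any randomized algorithm that makes $T$ rounds of $R$ queries, where
\[
T<c\Big\{\frac p{R\log p}+\Big(\frac p{\log(pR)}\Big)^{1/3}\Big\}.
\]
Then there are an origin-symmetric isotropic convex body $\cK$ and a choice of subgradients for which the output law $\nu$ satisfies
\[
\W(\nu,\pi)\geqslant c\sqrt p\qquad\text{and}\qquad \mathsf{TV}(\nu,\pi)\geqslant1/2 .
\]
This holds both when $\pi$ is uniform on $\cK$ and when $\pi\propto e^{-f_\cK}$.
\end{theorem}

The first term comes from a randomly rotated cube, for which a query exposes only one pair of facets. The second comes from a randomly rotated product of $k+1$ isotropic $\ell_q$-balls. Their exponents are tuned so that a vector chosen without knowledge of the remaining factors has its largest norm in the first of them. Each round then uncovers only one factor. The gaps between the norms are of order $1/k$ and their fluctuations are of order $\sqrt{k/p}$, which leads to $k\approx p^{1/3}$.

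Hiding the pieces of a maximum behind one another is Nemirovski's idea \cite{nem}. The exponent $1/3$ also appears in lower bounds for sampling with counting oracles \cite{agr} and with inexact diffusion scores (work of Kou and Wang, described in \cite{dog}). For exact log-concave potentials, the closest results are the following.
\begin{itemize}
\item[\textbf{a)}] Zhou, Wang and Sugiyama \cite{zws} obtain almost linearly many rounds, but at exponentially small total variation error.
\item[\textbf{b)}] Dogariu \cite{dog} works at constant total variation error. He obtains the sharp order $\log p$ for the much smaller class of potentials with a fixed condition number.
\end{itemize}
Theorem~\ref{thm:low} gives a polynomial bound at constant error. The mode, the mean and the covariance are all known in advance, so the difficulty does not come from locating or rounding the target.

\section{Discussion}

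Let $T^*(p,R,\eps)$ be the least number of rounds of $R$ queries in which an algorithm can guarantee $\W$-error at most $\eps\sqrt p$ on all isotropic log-concave targets. In this section, $\asymp$ means equality up to powers of $\log p$, for a fixed $\eps\leqslant1/2$ smaller than the constant $c$ of Theorem~\ref{thm:low}. The two theorems give $T^*\asymp\cT(p,R)$ for $1\leqslant R\leqslant e^p$.

\subsection{Consequences when parallel units are abundant}

\begin{corollary}
For $p^{2/3}\leqslant R\leqslant e^p$, we have $T^*(p,R,\eps)\asymp(p/\log R)^{1/3}$.
\end{corollary}

By the recently proved Kannan--Lov\'asz--Simonovits conjecture (see \cite{bkl}), the Langevin diffusion of an isotropic log-concave target has bounded relaxation time. For well-conditioned potentials, Picard iterations convert bounded diffusion time into polylogarithmically many rounds. The corollary shows that, from a cold start and without smoothness, no method with polynomially many units achieves this.

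\subsection{Consequences when parallel units are few}

\begin{corollary}
For $1\leqslant R\leqslant p^{2/3}$, we have $T^*(p,R,\eps)\asymp p/R$.
\end{corollary}

In the bounds of \cite{yd}, increasing $R$ improves the dependence on $\eps$, but the time never falls below $\kappa$. The next statement uses the normalization of that paper. It shows that a rough preconditioner removes $\kappa$ altogether.

\begin{corollary}
Let $f$ be $m$-strongly convex and let $p^{-1/2}\leqslant\eps\leqslant1/2$. Suppose that we are given $\hat x$ and $\widehat\Sigma$ such that
\[
\lambda^{-1}\widehat\Sigma\preccurlyeq\Sigma\preccurlyeq\widehat\Sigma,\qquad |\widehat\Sigma^{-1/2}(\bar x-\hat x)|\leqslant1/(10\sqrt\lambda).
\]
Then, for $1\leqslant R\leqslant e^p$, one can sample with $\W$-error at most $\eps\sqrt{p/m}$ in $L^C\,\cT(p,R)$ rounds.
\end{corollary}

To see this, apply Theorem~\ref{thm:up} with accuracy $\eps/(2\sqrt\lambda)$ to the law of $\widehat\Sigma^{-1/2}(X-\hat x)$, where $X\sim\pi$. Then use $\widehat\Sigma\preccurlyeq\lambda\Sigma\preccurlyeq(\lambda/m)\I$. Suitable estimates with bounded $\lambda$ can be formed from $O(p)$ samples \cite{alpt}. The cost of computing them from scratch, studied for instance in \cite{lpst}, is not included in our bounds.

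\subsection{Time versus total number of queries}

The time-optimal choices of parameters in \cite{yd} increase the total number of gradient evaluations by polynomial factors. No such trade-off arises here. With $R=\lceil p^{2/3}\rceil$, pILMC uses $L^Cp^{1/3}$ rounds and $L^Cp$ queries. Theorem~\ref{thm:low} with $R=1$ shows that even a sequential algorithm needs $cp/\log p$ queries. The algorithm performs $O(p)$ arithmetic operations per query. Line 6 of Algorithm~\ref{alg:in} is sequential but makes no queries, so our time bound concerns oracle rounds and not circuit depth.

Two limitations should be stressed. First, the dependence on $1/\eps$ and $\lambda$ is polynomial, with a large exponent that we have not optimized. In particular, we prove no upper bound in total variation, and we do not know whether $p^{1/3}$ rounds suffice in that metric. Second, we do not determine the optimal time for targets in arbitrary position.

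\appendix

\section{Proof of the upper bound for pILMC}\label{app:up}

Throughout this appendix, $X\sim\pi$ and $f(0)=0$. We use the following known facts.
\begin{itemize}
\item[(F1)] If $Z$ is isotropic and log-concave in $\RR^p$ and $\psi$ is a gauge, then $\E\psi(\xi)\leqslant C\log p\;\E\psi(Z)$ \cite[Theorem 1.5 and Corollary 1.6]{bk}.
\item[(F2)] If $Z$ is log-concave in $\RR^p$ and $\Cov Z\preccurlyeq\I$, then $\Var\chi(Z)\leqslant C\log p\;\E|\nabla\chi(Z)|^2$ for every locally Lipschitz $\chi$ \cite{klartag}.
\item[(F3)] $\E f(X)\leqslant\inf f+p$ \cite{bm}.
\item[(F4)] A centered real log-concave variable $Z$ of variance one has density at most $1$, and $\PP(Z\geqslant0)\geqslant1/e$ \cite{lv}. The density bound gives $\E|Z|=2\,\E Z_+\geqslant1/4$.
\item[(F5)] If $\nu$ has a smooth $t$-strongly convex potential, then for every probability measure $\rho$,
\[
\W^2(\rho,\nu)\leqslant\frac2t\KL(\rho\|\nu)\leqslant\frac1{t^2}\int\Big|\nabla\log\frac{d\rho}{d\nu}\Big|^2d\rho .
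\]
The second inequality is used only for smooth positive $d\rho/d\nu$. See \cite{ov}.
\end{itemize}

\textbf{Proof overview.} Lemma~\ref{lem:ext} collects the properties of $\varphi$, including the width bound. The sampling error then has three parts. Lemma~\ref{lem:loc} compares $\pi$ with a mixture of the laws $\nu_y\propto e^{-U_y}$. Lemma~\ref{lem:euler} bounds the error of the exact chain \eqref{eq:chain}. Lemma~\ref{lem:prox} bounds the error of Algorithm~\ref{alg:in}. We first state the lemmas and deduce the theorem from them.

\begin{lemma}\label{lem:ext}
Let Assumption~\ref{asm} hold, let $b\geqslant10p$, and set $\Lambda=C_0\sqrt\lambda\,b\log p$, where $C_0$ is a large universal constant.
\begin{itemize}
\item[(a)] The function $\varphi$ is convex and $\Lambda$-Lipschitz. It satisfies $\varphi(0)=0$, $-4p\leqslant\varphi\leqslant f$ and $\int e^{-\varphi}\leqslant e^{10p/b}\int e^{-f}$.
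\item[(b)] The function $F$ is convex and smooth, with $\varphi\leqslant F\leqslant\varphi+\sigma\Lambda$ and $\tr\nabla^2F\leqslant\Lambda/\sigma$.
\item[(c)] Let $J\geqslant1$. Given the answer at the origin, $J+1$ successive queries yield a vector $g(x)$ with $|g(x)|\leqslant\Lambda$ and
\[
\varphi(x')\geqslant\varphi(x)+\ip{g(x)}{x'-x}-12\cdot2^{-J}\Lambda^2|x|^2\qquad\text{for all }x'.
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:loc}
Let $\bar\nu$ be the mixture of the laws $\nu_y$ over $y\sim\mathcal N(0,t\I)$. Then
\[
\W(\pi,\bar\nu)\leqslant\sqrt{2(\sigma\Lambda+10p/b)/t}+C\sqrt{tp\log p}+|\bar x| .
\]
\end{lemma}

\begin{lemma}\label{lem:euler}
Let $H=\Lambda/\sigma+tp$. If $h\leqslant1$, $t\leqslant1$ and $\sigma\Lambda\leqslant p$, then the chain \eqref{eq:chain} satisfies
\[
\W^2(\mathrm{law}(\vartheta_{k_*}),\bar\nu)\leqslant\frac{40\,p}{Kht^2}+\frac{hH}t .
\]
\end{lemma}

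Given $r\geqslant\eta>0$ and $\varrho>0$, the parameters of Algorithm~\ref{alg:in} are
\begin{equation}\label{eq:par}
\begin{gathered}
\Gamma=5p+\frac{\mu r^2}2,\quad D=\sqrt{\frac{2\Gamma}\mu},\quad \Delta=\frac{\mu\eta^2}{80},\quad a=\varrho\sigma,\quad
N=\Big\lceil\Big(\frac{\Gamma^2D}{\Delta^2a}\Big)^{2/3}\Big\rceil,\\
A_0=\frac{N\Delta}\Gamma,\quad w=\frac{\Delta\sqrt N}D,\quad \beta=\frac{D^2}{N\Delta},\quad D_1=D+Na,\\
G=e^{\varrho^2/2}\Lambda+\mu(D_1+r),\quad n=\big\lceil(GNa/\Delta)^2\big\rceil .
\end{gathered}
\end{equation}
The bisection depth $J$ is the least positive integer with $12\cdot2^{-J}\Lambda^2(D_1^2+\sigma^2p)\leqslant\Delta/N$.

\begin{lemma}\label{lem:prox}
If $\sigma\Lambda\leqslant p$ and $|\omega|\leqslant r$, then the output of Algorithm~\ref{alg:in} satisfies
\[
\|\Pi_Dx_N-\Prox(\omega)\|_{\mathbb L_2}\leqslant\eta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
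With a small universal constant $c_0$, choose successively
\begin{gather*}
t=\frac{c_0\eps^2}{\log p},\qquad b=\frac{10p}{t^2},\qquad\sigma=\frac{t^2p}\Lambda,\qquad h=\frac{t^2p}H,\\
K=\Big\lceil\frac{40}{ht^3}\Big\rceil,\qquad\eta=\frac{\eps\sqrt p}{6K},\qquad r=\frac{49K^2p}\eta .
\end{gather*}
Then $h\leqslant t\leqslant1$, $\sigma\leqslant1$, $\sigma\Lambda\leqslant p$, $\mu\geqslant1$ and $\eta\leqslant\sqrt p\leqslant r$. Take $\varrho=1$ if $R\leqslant p^2$, and $\varrho^2=\frac12\log R$ otherwise.

\emph{Accuracy.} For $c_0$ small enough, Lemmas~\ref{lem:loc} and~\ref{lem:euler} give
\begin{equation}\label{eq:exact}
\W(\mathrm{law}(\vartheta_{k_*}),\pi)\leqslant\sqrt{2tp}+2\sqrt{tp}+C\sqrt{tp\log p}+|\bar x|\leqslant\tfrac23\eps\sqrt p+|\bar x| .
\end{equation}
Run the exact and the computed chains with the same $y$, $k_*$ and $(\xi_k)$. The map $\Prox$ is $1$-Lipschitz. Since $F(0)-\inf F\leqslant5p$, strong convexity gives $|\Prox(0)|\leqslant\sqrt{10p}$. Therefore
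\[
|\vartheta_{k+1}|\leqslant|\omega_k|+\sqrt{10p},\qquad|\omega_k|\leqslant|\vartheta_k|+|y|+\sqrt2\,|\xi_{k+1}| .
\]
Using $\E|\xi|^4\leqslant2p^2$, we obtain $\|\omega_k\|_{\mathbb L_4}\leqslant7K\sqrt p$ for $k<K$. Since $|\omega-\Pi_r\omega|\leqslant|\omega|^2/r$, it follows that $\|\omega_k-\Pi_r\omega_k\|_{\mathbb L_2}\leqslant\eta$. Applying Lemma~\ref{lem:prox} conditionally on its input,
\[
\|\hat\vartheta_{k+1}-\vartheta_{k+1}\|_{\mathbb L_2}\leqslant\eta+\|\Pi_r\hat\omega_k-\omega_k\|_{\mathbb L_2}\leqslant2\eta+\|\hat\vartheta_k-\vartheta_k\|_{\mathbb L_2}.
\]
The two chains thus stay within $2K\eta=\eps\sqrt p/3$ of each other in $\mathbb L_2$. Together with \eqref{eq:exact}, this proves the error bound.

\emph{Time.} Since $L\geqslant2$, constants can be absorbed into powers of $L$. Each of the quantities
\[
t,\quad\sigma,\quad h,\quad\mu,\quad K,\quad\Lambda/p,\quad\Gamma/p,\quad\Delta/p,\quad r/\sqrt p,\quad D/\sqrt p
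\]
lies in $[L^{-C},L^C]$. Moreover $a\leqslant\sqrt p\leqslant D$ and $\Delta\leqslant\Gamma$. Hence $N\leqslant2(\Gamma^2D/(\Delta^2a))^{2/3}$, which yields
\[
N\leqslant L^C(p/\varrho^2)^{1/3},\qquad N^3a^2\leqslant L^Cp,\qquad D_1\leqslant L^C\sqrt p .
\]
Consequently $G\leqslant L^Ce^{\varrho^2/2}p$, $J\leqslant L^C$, and
\[
nN\leqslant N+G^2N^3a^2/\Delta^2\leqslant N+L^Ce^{\varrho^2}p .
\]
One iteration of Algorithm~\ref{alg:in} takes at most $(J+1)\lceil2n/R\rceil$ rounds. The total is therefore at most
\[
1+K(J+1)\Big(N+\frac{2nN}R\Big)\leqslant L^C\Big\{\Big(\frac p{\varrho^2}\Big)^{1/3}+\frac{e^{\varrho^2}p}R\Big\}.
\]
If $R\leqslant p^2$, then $\varrho=1$ and $\log(eR)\leqslant2L$. If $p^2<R\leqslant e^p$, then $e^{\varrho^2}p/R=p/\sqrt R\leqslant1\leqslant p/\varrho^2$. In both cases the total is at most $L^C\,\cT(p,R)$.
\end{proof}

\subsection{Proofs of the technical lemmas}

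\begin{proof}[Proof of Lemma~\ref{lem:ext}]
For $g\ne0$, the variable $\ip gX$ has standard deviation at least $|g|/\sqrt\lambda$. Its mean is at most one tenth of this in absolute value. By (F4),
\begin{equation}\label{eq:depth}
\PP(\ip gX\geqslant0)\geqslant\frac1e-\frac1{10}>\frac14,\qquad
\E\ip gX_+\geqslant\Big(\frac18-\frac1{10}\Big)\frac{|g|}{\sqrt\lambda}=\frac{|g|}{40\sqrt\lambda}.
\end{equation}
The first inequality shows that $0$ is interior to $\dom f$. Applied to a subgradient of $f$ at $0$, it gives $\PP(f(X)\geqslant0)\geqslant1/4$. (This is trivial if the subgradient vanishes.) Markov's inequality and (F3) then give $\inf f\geqslant-4p$.

The perspective $S(x,s)=s\{f(x/s)+b\}$, defined for $s>0$, is positive, jointly convex and positively homogeneous. It is therefore subadditive. We have $\varphi=\inf_{s\geqslant1}S(\cdot,s)-b$, so $\varphi$ is convex, $\varphi\leqslant f$ and $\varphi(0)=0$. Define $\psi=\inf_{s>0}S(\cdot,s)$. This is a gauge, finite because $0$ is interior to $\dom f$, and
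\begin{equation}\label{eq:sub}
\psi\leqslant f+b,\qquad\varphi(x+v)\leqslant\varphi(x)+\psi(v).
\end{equation}
If $\ell=\ip g\cdot-\alpha$ is an affine minorant of $f$, then $S(x,s)\geqslant\ip gx+s(b-\alpha)$. Hence
\begin{equation}\label{eq:minor}
\ell\leqslant f\ \text{ and }\ \ell(0)\geqslant-b\quad\Longrightarrow\quad\ell\leqslant\varphi\ \text{ and }\ \ip g\cdot\leqslant\psi .
\end{equation}
In particular $\varphi\geqslant-4p$.

\emph{Radius and width.} By \eqref{eq:sub} and (F3), $\E\psi(X)\leqslant p+b\leqslant2b$. If $\ip g\cdot\leqslant\psi$, then \eqref{eq:depth} gives $|g|\leqslant80\sqrt\lambda\,b$. A gauge is the supremum of its linear minorants, so
\[
\psi(v)\leqslant80\sqrt\lambda\,b\,|v|\leqslant\Lambda|v| .
\]
Thus $\varphi$ is $\Lambda$-Lipschitz, and $\E\psi(X-\bar x)\leqslant\E\psi(X)+\psi(-\bar x)\leqslant10b$. The vector $\Sigma^{1/2}\xi$ is distributed as $\lambda^{-1/2}\xi$ plus an independent centered vector. Jensen's inequality and (F1), applied to the gauge $\psi\circ\Sigma^{1/2}$, now yield
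\begin{equation}\label{eq:width}
\E\psi(\xi)\leqslant\sqrt\lambda\;\E\psi(\Sigma^{1/2}\xi)\leqslant C\sqrt\lambda\log p\;\E\psi(X-\bar x)\leqslant\Lambda .
\end{equation}

\emph{The integral in (a).} The map $s\mapsto sf(x/s)$ is nonincreasing, because $f$ is convex and $f(0)=0$. Since $e^{-(s_0-1)b}=b\int_{s_0}^\infty e^{-(s-1)b}ds$ for every $s_0\geqslant1$,
\[
e^{-\varphi(x)}\leqslant b\int_1^\infty e^{-sf(x/s)-(s-1)b}\,ds\leqslant b\int_1^\infty e^{-f(x/s)}e^{-(s-1)(b-4p)}\,ds .
\]
Integrate in $x$ and use $s^p\leqslant e^{p(s-1)}$. This gives $\int e^{-\varphi}/\int e^{-f}\leqslant b/(b-5p)\leqslant e^{10p/b}$.

\emph{Claim (b).} Jensen's inequality gives $F\geqslant\varphi$, while \eqref{eq:sub} and \eqref{eq:width} give $F\leqslant\varphi+\sigma\Lambda$. At every point $z$ of differentiability, \eqref{eq:sub} implies $\ip{\nabla\varphi(z)}\cdot\leqslant\psi$. By Gaussian integration by parts,
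\[
\sigma\tr\nabla^2F(x)=\E\ip{\nabla\varphi(x+\sigma\xi)}\xi\leqslant\E\psi(\xi)\leqslant\Lambda .
\]

\emph{Claim (c).} When the query at $\theta x$ returns a subgradient, let $\ell_\theta$ be the corresponding affine minorant of $f$, which is exact at $\theta x$. Call $\theta\in[0,1]$ \emph{low} if this happens and $\ell_\theta(0)\geqslant-b$, and \emph{high} otherwise. The value $0$ is low. If $1$ is low, \eqref{eq:minor} shows that the slope of $\ell_1$ is a subgradient of $\varphi$ at $x$, and we return it.

Otherwise, $J$ bisection steps produce a low value $\theta$ and a high value $\theta'=\theta+\tau$, where $\tau=2^{-J}$. We define an affine function $\ell$ with $\ell(0)=-b$ as follows.
\begin{itemize}
\item If the query at $\theta'x$ returned a subgradient, let $\ell$ be the convex combination of $\ell_\theta$ and $\ell_{\theta'}$ with this value at $0$.
\item If it returned a vector $n$, let $\ell=\ell_\theta+\alpha\ip n{\cdot-\theta'x}$ for the appropriate $\alpha\geqslant0$. Such an $\alpha$ exists because $0$ is interior to $\dom f$, so that $\ip n{\theta'x}>0$.
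\end{itemize}
In both cases $\ell\leqslant f$ and $\ell(\theta'x)\geqslant\ell_\theta(\theta'x)$. We return the slope $g$ of $\ell$. By \eqref{eq:minor}, $\ell\leqslant\varphi$, and both $\ell$ and $\ell_\theta$ are $\Lambda$-Lipschitz. It remains to bound $\varphi(x)-\ell(x)$. With $\delta=2\tau\Lambda|x|$,
\[
\theta\ip gx=\ell(\theta x)+b\geqslant f(\theta x)+b-\delta .
\]
Suppose $\delta\leqslant b/10$. The right-hand side is then at least $b/2$, so $\theta>0$ and $1/\theta\leqslant2\Lambda|x|/b$. Taking $s=1/\theta$ in \eqref{eq:phi},
\[
\ell(x)\geqslant\frac{f(\theta x)+b}\theta-b-\frac\delta\theta\geqslant\varphi(x)-\frac{2\delta\Lambda|x|}b .
\]
Suppose instead $\delta>b/10$. Then $b<10\Lambda|x|$, and
\[
\varphi(x)-\ell(x)\leqslant2\Lambda|x|+b\leqslant12\Lambda|x|\leqslant120\,\delta\Lambda|x|/b .
\]
Since $b\geqslant20$, in both cases $\varphi(x)-\ell(x)\leqslant12\tau\Lambda^2|x|^2$.
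\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Let $Y=tX+\sqrt t\,\xi$, and let $\pi_y$ be the law of $X$ given $Y=y$. If $X$ had the law $\nu\propto e^{-F}$ instead, this conditional law would be $\nu_y$. The chain rule for the divergence and Lemma~\ref{lem:ext} give
\[
\E\KL(\pi_Y\|\nu_Y)\leqslant\KL(\pi\|\nu)=\E(F-f)(X)+\log\frac{\int e^{-F}}{\int e^{-f}}\leqslant\sigma\Lambda+\frac{10p}b .
\]
By (F5) and the joint convexity of $\W^2$,
\[
\W^2(\pi,\E\nu_Y)\leqslant2(\sigma\Lambda+10p/b)/t .
\]

Next, (F5) gives $\W(\nu_y,\nu_{y'})\leqslant|y-y'|/t$. The density of $Y$ with respect to $\mathcal N(0,t\I)$ is $\E\exp(\ip yX-t|X|^2/2)$. Its logarithmic gradient is $M(y)=\E[X\mid Y=y]$. Applying (F5) once more, this time to $\mathcal N(0,t\I)$,
\[
\W(\E\nu_Y,\bar\nu)\leqslant t^{-1}\W\big(\mathrm{law}(Y),\mathcal N(0,t\I)\big)\leqslant\|M(Y)\|_{\mathbb L_2}.
\]

We bound the last term by a maximal correlation argument, in the spirit of \cite{ko}. Fix a coordinate $j$. Put $V=\Var M_j(Y)$ and $\chi(x)=\E M_j(tx+\sqrt t\,\xi)$. The map $M$ is Lipschitz, since its Jacobian is the covariance of the $t$-strongly log-concave law $\pi_y$. We have $\nabla\chi(x)=\sqrt t\,\E[M_j(tx+\sqrt t\,\xi)\,\xi]$, so Bessel's inequality gives
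\[
|\nabla\chi(x)|^2\leqslant t\Var(M_j(Y)\mid X=x).
\]
By (F2), $\Var\chi(X)\leqslant CtV\log p$. On the other hand,
\[
V=\Cov(X_j,M_j(Y))=\Cov(X_j,\chi(X))\leqslant\sqrt{\Var\chi(X)} .
\]
Hence $V\leqslant Ct\log p$, and $\E|M(Y)|^2\leqslant|\bar x|^2+Ctp\log p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:euler}]
The argument is a pathwise version of the telescoping analyses in \cite{dmm,sr}. Fix $y$ and write $U=U_y$. This function is $t$-strongly convex and $\tr\nabla^2U\leqslant H$. In particular, $\nabla U$ is Lipschitz. Let
\[
dZ_s=-\nabla U(Z_s)\,ds+\sqrt2\,dW_s,\qquad Z_0\sim\nu_y,
\]
be the stationary Langevin diffusion. Couple it with \eqref{eq:chain} through $\sqrt h\,\xi_{k+1}=W_{(k+1)h}-W_{kh}$. Put $\bar U=\int U\,d\nu_y$ and $e_k=\E|Z_{kh}-\vartheta_k|^2$.

For $s\in[kh,(k+1)h]$, let $V_s=\vartheta_k+\sqrt2(W_s-W_{kh})$. By convexity,
\[
\frac d{ds}|Z_s-V_s|^2=-2\ip{\nabla U(Z_s)}{Z_s-V_s}\leqslant2\{U(V_s)-U(Z_s)\}.
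\]
It\^o's formula gives $\E U(V_s)\leqslant\E U(\vartheta_k)+(s-kh)H$. Writing $Z$ and $V$ for the values at time $(k+1)h$, we get
\[
\E|Z-V|^2\leqslant e_k+2h\{\E U(\vartheta_k)-\bar U\}+h^2H .
\]
The point $\vartheta_{k+1}$ minimizes $2hU+|\cdot-V|^2$. By strong convexity,
\[
(1+ht)|Z-\vartheta_{k+1}|^2\leqslant|Z-V|^2+2h\{U(Z)-U(\vartheta_{k+1})\}.
\]
Since $\E U(Z)=\bar U$, the last two displays give
\[
(1+ht)\,e_{k+1}\leqslant e_k+2h\,\E\{U(\vartheta_k)-U(\vartheta_{k+1})\}+h^2H .
\]
Summing over $k$, with $\Gamma_y=U(0)-\min U$,
\[
\frac1K\sum_{k=1}^Ke_k\leqslant\frac{e_0+2h\Gamma_y}{Kht}+\frac{hH}t .
\]
From $F(0)\leqslant p$ and $F\geqslant-4p$, we have $\Gamma_y\leqslant5p+|y|^2/(2t)$. Its mean over $y$ is at most $6p$. The minimizer $x^\circ$ of $U$ satisfies $|x^\circ|^2\leqslant2\Gamma_y/t$. Integration by parts gives
\[
t\,\E|Z_0-x^\circ|^2\leqslant\E\ip{\nabla U(Z_0)}{Z_0-x^\circ}=p .
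\]
Thus $e_0\leqslant(4\Gamma_y+2p)/t$, and the mean of $e_0+2h\Gamma_y$ over $y$ is at most $38p/t$. Averaging the couplings over $y$ and $k_*$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
Let $x^*=\Prox(\omega)$. Let $\Phi$ be the function $F+\frac\mu2|\cdot-\omega|^2$ minus its minimum. Then $\Phi(0)\leqslant\Gamma$, and $|x^*|\leqslant D$ by strong convexity. The point $x_{k+1}$ is a convex combination of $x_k$ and $\bar u$. By induction, $|x_k|\leqslant D+ka$ and all the balls $B(q,a)$ lie in $B(0,D_1)$. Put $s=G/\sqrt n$. From \eqref{eq:par} and $\Delta\leqslant\Gamma$,
\begin{equation}\label{eq:rel}
s\leqslant\frac\Delta{Na}\leqslant w,\qquad\beta w^2=\Delta,\qquad A_0aw\geqslant\Gamma,\qquad A_k+1\leqslant2N\quad(k<N).
\end{equation}

\emph{One batch.} Fix $k$ and condition on the previous iterations. For $u\in B(q,a)$, a Gaussian change of measure gives
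\[
\E\,\widehat\cG(u,\xi)=\cG(u):=\E\,g(u+\sigma\xi)+\mu(u-\omega).
\]
The exponential weight has second moment at most $e^{\varrho^2}$, so $\E|\widehat\cG(u,\xi)|^2\leqslant G^2$. Averaging Lemma~\ref{lem:ext}(c) over a Gaussian shift and using the choice of $J$,
\begin{equation}\label{eq:subg}
\Phi(x)\geqslant\Phi(u)+\ip{\cG(u)}{x-u}-\Delta/N\qquad\text{for all }x.
\end{equation}
Write $\widehat\cG_i=\widehat\cG(u_i,\xi_i)$ and $\bar g=\frac1n\sum_i\cG(u_i)$. Expanding $|u_{i+1}-u|^2$ and summing gives the usual inequality for projected gradient steps: for all $u\in B(q,a)$ simultaneously,
\[
\frac1n\sum_i\ip{\widehat\cG_i}{u_i-u}\leqslant\frac{as}2+\frac{as}{2nG^2}\sum_i|\widehat\cG_i|^2 .
\]
The right-hand side has mean at most $as$. Choose $u$ to minimize $\ip{\hat g}u$ over $B(q,a)$. The vectors $\widehat\cG_i-\cG(u_i)$ are martingale differences, so
\[
\E\Big|\frac1n\sum_i\ip{\widehat\cG_i-\cG(u_i)}{u_i-q}\Big|\leqslant as,\qquad\E|\hat g-\bar g|^2\leqslant s^2 .
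\]
Hence there is a random variable $\zeta\geqslant0$ such that
\begin{equation}\label{eq:ball}
\frac1n\sum_i\ip{\cG(u_i)}{u_i-q}\leqslant\zeta-a|\hat g|,\qquad\E\zeta\leqslant2as .
\end{equation}
Given $(\xi_i)$, the factor $\gamma_k$ is fixed, and $g'$ has mean $\bar g$ and total variance at most $s^2$. Since $\gamma_k|\bar g|\leqslant w+|\hat g-\bar g|$,
\begin{equation}\label{eq:noise}
\E[\gamma_k(g'-\bar g)]=0,\qquad\E|\gamma_kg'|^2\leqslant2w^2+3s^2\leqslant5w^2 .
\end{equation}

\emph{One iteration.} Apply \eqref{eq:subg} with $u=u_i$ and
\[
x=\frac{A_kx_k+x^*}{A_k+1}=q-\frac{z_k-x^*}{A_k+1},
\]
and average over $i$. By convexity and \eqref{eq:ball},
\[
(A_k+1)\Phi(\bar u)\leqslant A_k\Phi(x_k)+(A_k+1)\big(\zeta-a|\hat g|+\Delta/N\big)+\ip{\bar g}{z_k-x^*}.
\]
Multiply by $\gamma_k$ and add $(1-\gamma_k)A_k\Phi(x_k)$. Note that $\gamma_k|\hat g|\geqslant w(1-\gamma_k)$, because $\gamma_k|\hat g|=w$ whenever $\gamma_k<1$. Using convexity and \eqref{eq:rel}, we obtain
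\[
A_{k+1}\Phi(x_{k+1})+\Gamma(1-\gamma_k)\leqslant A_k\Phi(x_k)+2N\zeta+2\Delta+\gamma_k\ip{\bar g}{z_k-x^*}.
\]
Since $x^*\in B(0,D)$, we also have
\[
\frac{|z_{k+1}-x^*|^2}{2\beta}\leqslant\frac{|z_k-x^*|^2}{2\beta}-\gamma_k\ip{g'}{z_k-x^*}+\frac\beta2|\gamma_kg'|^2 .
\]
Let $\mathcal E_k=A_k\Phi(x_k)+|z_k-x^*|^2/(2\beta)$. Adding the two inequalities and using \eqref{eq:rel}, \eqref{eq:ball} and \eqref{eq:noise},
\[
\E[\mathcal E_{k+1}+\Gamma(1-\gamma_k)]\leqslant\E\,\mathcal E_k+4\Delta+2\Delta+\tfrac52\Delta .
\]

\emph{Conclusion.} We have $\mathcal E_0\leqslant\frac32N\Delta$ and $A_N\geqslant\sum_k\gamma_k$. Summing over $k$,
\[
N\,\E\min\{\Phi(x_N),\Gamma\}\leqslant\E\sum_{k<N}\{\gamma_k\Phi(x_N)+(1-\gamma_k)\Gamma\}\leqslant10N\Delta .
\]
Finally,
\[
|\Pi_Dx_N-x^*|^2\leqslant\min\Big\{\frac2\mu\Phi(x_N),\,4D^2\Big\}\leqslant\frac8\mu\min\{\Phi(x_N),\Gamma\},
\]
and the mean of the right-hand side is at most $80\Delta/\mu=\eta^2$.
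\end{proof}

\section{Proof of the lower bound}\label{app:low}

\textbf{Proof overview.} For each of the two terms in Theorem~\ref{thm:low}, we rotate a fixed body by a Haar orthogonal matrix $O$, independent of the seed of the algorithm. We then exhibit a Lipschitz function that separates the target from the output.

Two standard facts are used repeatedly. The first is Gaussian concentration: if $\chi$ is $\alpha$-Lipschitz, then $\PP(|\chi(\xi)-\E\chi(\xi)|>u)\leqslant2e^{-u^2/(2\alpha^2)}$. The second is rotation invariance.
\begin{itemize}
\item[(R)] Suppose that $x$ is a function of the seed and of a fixed set of rows of $O$. Conditionally on these, the remaining coordinates of $Ox$ are distributed as $\rho\,\xi/|\xi|$, where $\rho\geqslant0$ is a constant and $\xi$ is standard Gaussian in the remaining dimension.
\end{itemize}

\subsection{Auxiliary lemmas}

Let $\hat\vartheta$ be the output of the algorithm and let $Z$ be uniform on $\cK$. We say that the algorithm \emph{fails on} $\cK$ if there is a positively homogeneous $5$-Lipschitz function $\Psi$ such that
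\begin{equation}\label{eq:fail}
\PP\big(\Psi(Z)\geqslant0.01\sqrt p\big)\geqslant\tfrac78,\qquad\PP\big(\Psi(\hat\vartheta)\leqslant0\big)\geqslant\tfrac34 .
\end{equation}
In the next two lemmas, $p$ is large enough and $c_1$ is a small universal constant.

\begin{lemma}\label{lem:cube}
If $RT\leqslant c_1p/\log p$, then the algorithm fails on some rotation of $[-\sqrt3,\sqrt3]^p$.
\end{lemma}

\begin{lemma}\label{lem:chain}
If $1\leqslant T\leqslant c_1(p/\log(pR))^{1/3}$, then the algorithm fails on some origin-symmetric isotropic convex body.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:low}}

If $c\leqslant c_1/2$, one of the two lemmas applies. (The first covers $T=0$.) So \eqref{eq:fail} holds for some origin-symmetric isotropic body $\cK$.

A draw from the density proportional to $e^{-f_\cK}$ can be written as $SZ$. Here $S$ is independent of $Z$, and $S\sqrt{(p+1)(p+2)}$ has the Gamma distribution with shape $p+1$. In particular $\E S^2=1$, so this density is isotropic, and $\PP(S\geqslant1/2)\geqslant7/8$ for large $p$.

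By homogeneity, both targets give mass at least $3/4$ to the set $\{\Psi\geqslant0.005\sqrt p\}$. The output law gives mass at least $3/4$ to $\{\Psi\leqslant0\}$. Hence the total variation distance is at least $1/2$. Under any coupling, the two vectors are at distance at least $0.001\sqrt p$ with probability at least $1/2$. This gives $\W(\nu,\pi)\geqslant c\sqrt p$. \qed

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
Let $o_1,\dots,o_p$ be the rows of $O$, and let $\|x\|_\cK=\max_i|\ip{o_i}x|/\sqrt3$. The answer at $x$ can be computed from $x$ and $o_i$, where $i$ is the smallest maximizing index. We may therefore give the pair $(i,o_i)$ to the algorithm. Set
\[
\Psi(x)=\|Ox\|_1/\sqrt p-0.82\,|x| .
\]
The coordinates of $OZ$ are independent, with variance $1$ and mean absolute value $\sqrt3/2>0.86$. The law of large numbers gives the first inequality in \eqref{eq:fail}, for every $O$.

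For $\iota\in\{1,\dots,p\}^{RT}$, let $\hat\vartheta_\iota$ be the output when the $j$th query is answered by $(\iota_j,o_{\iota_j})$, whether or not this answer is correct. We extend the algorithm arbitrarily to inconsistent answers. The true output is one of the vectors $\hat\vartheta_\iota$.

Fix $\iota$. The vector $\hat\vartheta_\iota$ depends only on the seed and on at most $RT$ rows of $O$. Let $v$ consist of the other coordinates of $O\hat\vartheta_\iota$; there are at least $p/2$ of them. Since $\sqrt{2/\pi}<0.8$, fact (R) and Gaussian concentration give $\|v\|_1\leqslant0.81\sqrt p\,|v|$ with probability at least $1-Ce^{-cp}$. On this event,
\[
\|O\hat\vartheta_\iota\|_1\leqslant\big(0.81\sqrt p+\sqrt{RT}\big)|\hat\vartheta_\iota|\leqslant0.82\sqrt p\,|\hat\vartheta_\iota| .
\]
There are $p^{RT}\leqslant e^{c_1p}$ sequences $\iota$. For small $c_1$, a union bound gives $\PP(\Psi(\hat\vartheta)\leqslant0)\geqslant3/4$, jointly over $O$ and the seed. The same bound therefore holds for some fixed $O$.
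\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
\emph{The factors.} For $q\in[1,2]$, let $r_q$ be the radius for which the $\ell_q$-ball in $\RR^n$ is isotropic. Its norm is $\|\cdot\|_q/r_q$. If $Y$ is uniform on this ball, then (F4) gives
\[
r_q\geqslant\E\|Y\|_q\geqslant n^{1/q-1}\,\E\|Y\|_1\geqslant n^{1/q}/4 .
\]
Since $\|x\|_q\leqslant n^{1/q-1/2}|x|$, the norm is $(4/\sqrt n)$-Lipschitz. We have $r_2^2=n+2$ and $r_1^2=(n+1)(n+2)/2$. Thus the Gaussian mean $\E\|\xi\|_q/r_q$ is less than $1$ at $q=2$, and tends to $2/\sqrt\pi>1.12$ at $q=1$ as $n\to\infty$. By continuity in $q$, for large $n$ it takes every value in $[1.05,1.1]$.

\emph{The body.} Split the rows of $O$ into blocks $O_1,\dots,O_{T+1}$. The first $T$ blocks have $\lfloor p/(2T)\rfloor$ rows each, and the last has the remaining $n_*\geqslant p/2$ rows. Every block has at least $p/(4T)\geqslant p^{2/3}$ rows. On block $j$, choose a norm $\mathsf N_j$ of the above form with
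\[
\E\,\mathsf N_j(\xi)=1.1-0.05\,(j-1)/T .
\]
Define $\|x\|_\cK=\max_j\mathsf N_j(O_jx)$. The body $\cK$ is a rotated product of isotropic bodies, so it is isotropic. Fix a measurable subgradient selection $g_j$ for each $\mathsf N_j$. The oracle returns $\|x\|_\cK$ and $O_j^\top g_j(O_jx)$, where $j$ is the smallest maximizing index.

\emph{One block per round.} Consider a modified run in which round $k$ is answered by the same rule, with the maximum restricted to $j\leqslant k$. In this run, a query $x$ of round $k$ is a function of the seed and of $O_1,\dots,O_{k-1}$. By (R), the vector $(O_jx)_{j\geqslant k}$ is conditionally distributed as a common nonnegative multiple of independent standard Gaussian blocks $(\xi_j)_{j\geqslant k}$.

Gaussian concentration shows that, outside an event of probability $2(T+1)e^{-cp/T^3}$,
\[
|\mathsf N_j(\xi_j)-\E\,\mathsf N_j(\xi_j)|\leqslant0.02/T\qquad\text{for all }j\geqslant k.
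\]
Consecutive means differ by $0.05/T$. So in this case $\mathsf N_k(O_kx)\geqslant\mathsf N_j(O_jx)$ for all $j>k$, and the modified answer at $x$ is the true one. For small $c_1$,
\[
2RT(T+1)\,e^{-cp/T^3}\leqslant4pR\,(pR)^{-c/c_1^3}\leqslant1/8 .
\]
By a union bound over the $RT$ queries and induction on the rounds, the modified and true runs coincide with probability at least $7/8$.

\emph{The test.} Set
\[
\Psi(x)=|O_{T+1}x|-0.97\sqrt{n_*}\;\mathsf N_{T+1}(O_{T+1}x).
\]
This function is positively homogeneous and $5$-Lipschitz. The vector $Y=O_{T+1}Z$ is isotropic and log-concave in $\RR^{n_*}$, and $\mathsf N_{T+1}(Y)\leqslant1$. By (F2), $\Var|Y|\leqslant C\log p$. Hence $|Y|\geqslant0.99\sqrt{n_*}$ with probability at least $7/8$, and then $\Psi(Z)\geqslant0.02\sqrt{n_*}\geqslant0.01\sqrt p$.

The output of the modified run is a function of the seed and of $O_1,\dots,O_T$. By (R), its last block is distributed as a nonnegative multiple of a standard Gaussian vector $\xi\in\RR^{n_*}$. With probability at least $7/8$, we have both $\mathsf N_{T+1}(\xi)\geqslant1.045$ and $|\xi|\leqslant1.01\sqrt{n_*}$. Since $0.97\times1.045>1.01$, the function $\Psi$ is then nonpositive at this output.

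Therefore $\PP(\Psi(\hat\vartheta)\leqslant0)\geqslant3/4$ in the true run, jointly over $O$ and the seed. The same bound holds for some fixed $O$, which proves \eqref{eq:fail}.
\end{proof}

\end{document}
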